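\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=6.5in,textheight=8.5in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bA}{\mathbf A}
\newcommand{\bD}{\mathbf D}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bP}{\mathbf P}
\newcommand{\bU}{\mathbf U}
\newcommand{\bX}{\mathbf X}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\MCG}{MCG}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Polycyclic-by-hyperbolic groups]{The isomorphism problem for polycyclic-by-hyperbolic groups}
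\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the isomorphism problem for groups having a virtually polycyclic normal subgroup whose quotient is a one-ended hyperbolic group without Fuchsian piece. The action of the quotient is arbitrary. Fuchsian pieces are allowed if they act through finite groups of outer automorphisms, and every hyperbolic quotient is allowed if the whole outer action is finite.

For residually finite quotients, taken up to commensurability, this determines exactly when the problem is solvable.

The proof compares extensions modulo the Dehn twists of the JSJ decomposition. This is an orbit problem for a matrix group that is in general not arithmetic, but whose commutator part is.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The isomorphism problem, between arithmetic and geometry}

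Two of the main classes of groups in which isomorphism can be decided owe this property to unrelated theories. For nilpotent groups \cite{GS2}, and then for virtually polycyclic groups \cite{Seg}, the solution comes from the algorithms of Grunewald and Segal for arithmetic groups \cite{GS1}. For hyperbolic groups it comes from equations and actions on trees, through the work of Sela \cite{Sela}, Dahmani and Groves \cite{DGr}, and Dahmani and Guirardel \cite{DG}.

There are two natural ways to combine the two classes. The first is to place the polycyclic groups at the cusps of a relatively hyperbolic group. Dahmani and Touikan \cite{DT} treat this situation for virtually torsion-free groups with nilpotent cusps. The second is to form extensions, and it is our subject.

\subsection{On extensions of hyperbolic groups}

A group $G$ is \emph{polycyclic-by-hyperbolic} if there is an exact sequence
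\[ 1\to P\to G\to Q\to 1 \]
with $P$ virtually polycyclic and $Q$ hyperbolic. We always take $P$ as large as possible. We call $Q$ the \emph{hyperbolic quotient} of $G$, and the outer action $\psi\colon Q\to\Out(P)$ its \emph{monodromy}. Examples are the fundamental groups of bundles over closed negatively curved manifolds whose fibres are tori, nilmanifolds or solvmanifolds.

The closest positive result that we know is due to Bridson and Reeves \cite{BR}, who solved the isomorphism problem for \emph{central} extensions of hyperbolic groups. In the other direction, Zimmermann \cite{Zim} found that the problem becomes unsolvable for free abelian kernels once monodromy is permitted; see also Levitt \cite{Lev2}. The quotients responsible for this are free groups and surface groups. It remains to know whether other hyperbolic groups cause the same trouble.

We show that only the free and surface parts of a hyperbolic group do. If $Q$ is one-ended, its \emph{Fuchsian pieces} are the maximal hanging Fuchsian vertex groups of Bowditch's JSJ decomposition \cite{Bow}. If $Q$ is virtually a closed surface group, we count $Q$ itself as its only Fuchsian piece.

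\begin{thm}\label{thm:first}
The isomorphism problem is solvable for polycyclic-by-hyperbolic groups whose hyperbolic quotient is one-ended and has no Fuchsian piece.
\end{thm}

The input consists of two finite presentations and nothing else.

\subsection{An example}

Let $Q=B_1*_{\langle c\rangle}B_2$ be an amalgam of two rigid hyperbolic groups, and let $\rho\colon Q\to\GL_n(\Z)$ be a representation. If $z\in\GL_n(\Z)$ commutes with $\rho(c)$, we can bend $\rho$: let $\rho_z$ agree with $\rho$ on $B_1$, and with $z\rho z^{-1}$ on $B_2$. Write $Z_i$ for the centralizer of $\rho(B_i)$ in $\GL_n(\Z)$. There is an isomorphism $\Z^n\rtimes_\rho Q\to\Z^n\rtimes_{\rho_z}Q$ inducing a power of the Dehn twist of $Q$ exactly when
\[ z\in Z_1\,\langle\rho(c)\rangle\,Z_2 . \]

Two features are visible here. First, the group $\rho(Q)$ may have an unsolvable membership problem, but it does not appear in the condition. Second, although $Z_1$ and $Z_2$ are arithmetic, the group $\langle\rho(c)\rangle$ usually has infinite index in the integer points of its Zariski closure, so \cite{GS1} does not answer the question. For a general graph of groups there is one such condition for each edge, and they share their unknowns. We will express all of them by asking whether one matrix group meets one algebraic coset.

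\subsection{Main results}

Theorem \ref{thm:first} is a case of the following statement.

\begin{thm}\label{thm:main}
There is an algorithm that takes finite presentations of two polycyclic-by-hyperbolic groups $G,G'$ and decides whether they are isomorphic, provided that the hyperbolic quotient $Q$ and the monodromy $\psi$ of $G$ satisfy one of the following:
\begin{itemize}
\item[(a)] $\Out(Q)$ is finite;
\item[(b)] $\psi(Q)$ is finite;
\item[(c)] $Q$ is one-ended, and each Fuchsian piece has finite image under $\psi$.
\end{itemize}
\end{thm}

Case (b) contains the central extensions of \cite{BR}. The next result shows that Theorem \ref{thm:first} is optimal among residually finite quotients, up to commensurability.

\begin{thm}\label{thm:dichotomy}
For a non-elementary, residually finite hyperbolic group $Q$, the following are equivalent.
\begin{enumerate}
\item $Q$ is one-ended and has no Fuchsian piece.
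\item The isomorphism problem is solvable for polycyclic-by-hyperbolic groups whose hyperbolic quotient is quasi-isometric to $Q$.
\item For each subgroup $Q'$ of finite index in $Q$, the isomorphism problem is solvable for the groups $\Z^4\rtimes Q'$.
\end{enumerate}
\end{thm}

The new implication is $(1)\Rightarrow(2)$. For $(3)\Rightarrow(1)$ we transport the known unsolvable instances to a suitable finite index subgroup.

\begin{cor}\label{cor:manifolds}
Homeomorphism is decidable for closed triangulated manifolds of dimension at least $5$ that are bundles, with infrasolvmanifold fibre, over closed negatively curved manifolds of dimension at least $3$.
\end{cor}

Our results do not decide every intermediate case. In particular we leave the following open.

\begin{question}
Is the isomorphism problem solvable when the kernel is $\Z^2$ or $\Z^3$ and the hyperbolic quotient is arbitrary? Is it solvable when the monodromy has virtually solvable image?
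\end{question}

\subsection{Algorithmic problems in almost arithmetic groups}

We now describe the algebraic input. For $\Gamma\le\GL_n(\Z)$, let $\overline\Gamma$ be its Zariski closure in $\GL_n(\C)$, and let $\bD(\Gamma)$ be the derived group of the identity component of $\overline\Gamma$. For $\bX\subset\GL_n(\C)$ put $\bX(\Z)=\bX\cap\GL_n(\Z)$.

\begin{defn}
A group $\Gamma\le\GL_n(\Z)$ is \emph{almost arithmetic} if $\Gamma\cap\bD(\Gamma)$ has finite index in $\bD(\Gamma)(\Z)$. It is \emph{explicit} if it comes with a finite generating set and an algorithm deciding which matrices belong to it.

An \emph{algebraic coset} is a subset $\bX\subset\GL_n(\C)$, possibly empty, given by polynomial equations over $\Q$, such that $xy^{-1}z\in\bX$ for all $x,y,z\in\bX$.
\end{defn}

\begin{thm}\label{thm:algebra}
\begin{enumerate}
\item Given a virtually polycyclic group $P$, one can compute an embedding $P\le\GL_n(\Z)$ and an explicit almost arithmetic group $A\le\GL_n(\Z)$ normalizing $P$, such that conjugation gives an isomorphism $A\to\Aut(P)$.
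\item Given an explicit almost arithmetic group $\Gamma$ and an algebraic coset $\bX$, one can decide whether $\Gamma\cap\bX$ is empty. If $\bX$ is a subgroup, then $\Gamma\cap\bX$ is almost arithmetic and can be made explicit.
\end{enumerate}
\end{thm}

The ideas behind this statement are classical. Extending the orbit algorithm of \cite{GS1} by a solvable group is the method of Segal \cite{Seg}, and the relation of $\Aut(P)$ to arithmetic groups is studied in \cite{Weh2,BG}. We give a proof because we need this particular form.

\subsection{Organization}

Section \ref{sec:setting} explains how to recover the extension from a presentation, and recalls the structure of $\Out(Q)$. In Section \ref{sec:twists} we decide whether two extensions differ by a product of Dehn twists. In Section \ref{sec:orbits} we show that, under the hypotheses of Theorem \ref{thm:main}, an orbit of $\Out(Q)$ is a finite union of orbits of a group of twists. The main results are proved in Section \ref{sec:solving}. Section \ref{sec:algebra} proves Theorem \ref{thm:algebra} and does not depend on the other sections.

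\section{Setting}\label{sec:setting}

\subsection{Known algorithms}

We write $\ad_g$ for the map $x\mapsto gxg^{-1}$. The following results will be used throughout.

\begin{thm}[Segal \cite{Seg}; see also \cite{BCRS}]\label{thm:segal}
The isomorphism problem is solvable for virtually polycyclic groups, and one can compute a finite generating set of the automorphism group of such a group.
\end{thm}

\begin{thm}[Dahmani--Guirardel \cite{DG}]\label{thm:dg}
The isomorphism problem is solvable for hyperbolic groups, and one can compute a finite generating set of the automorphism group of such a group.
\end{thm}

We also use the basic algorithms of \cite{BCRS}. From generators of a virtually polycyclic subgroup of $\GL_n(\Z)$, they compute a presentation and decide membership. In virtually polycyclic groups, they compute kernels and intersections of subgroups. Finally, the finite presentations of virtually polycyclic groups are recursively enumerable, and so are those of hyperbolic groups \cite{Pap}.

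\subsection{Extensions and vertical isomorphisms}

In a non-elementary hyperbolic group, every virtually polycyclic normal subgroup is finite, and there is a largest one. Hence a polycyclic-by-hyperbolic group $G$ has a largest virtually polycyclic normal subgroup $P$, which is characteristic. It is the only virtually polycyclic normal subgroup whose quotient is either trivial, or non-elementary hyperbolic without non-trivial finite normal subgroup.

Fix $P$ and $Q$, and let $E$ be an extension $1\to P\to G\xrightarrow{\pi}Q\to1$. An isomorphism $G\to G'$ between two such extensions is \emph{vertical} if it induces the identity on $Q$. It may restrict to any automorphism of $P$. We write $[E]$ for the class of $E$ up to vertical isomorphism.

For $\alpha\in\Aut(Q)$, let $\alpha E$ be the extension obtained by replacing $\pi$ with $\alpha\circ\pi$. An isomorphism $G\to G'$ inducing $\alpha$ is the same thing as a vertical isomorphism $\alpha E\to E'$. Inner automorphisms of $Q$ lift to $G$, so $\Out(Q)$ acts on the set of classes. When $P$ is the largest virtually polycyclic normal subgroup of both groups, we get
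\begin{equation}\label{eq:orbit}
G\simeq G'\iff [E']\in\Out(Q)\cdot[E].
\end{equation}

\subsection{Finding the extension}

Let $Q=\langle x_1,\dots,x_k\mid r_1,\dots,r_l\rangle$. A choice of lifts of the $x_i$ to $G$ gives a presentation
\begin{equation}\label{eq:pres}
G=\langle P,x_1,\dots,x_k\mid x_ipx_i^{-1}=a_i(p)\ (p\in P),\ \ r_j=w_j\rangle,
\end{equation}
where $a_i\in\Aut(P)$, $w_j\in P$, and $r_j(a_1,\dots,a_k)=\ad_{w_j}$. The extension is \emph{explicit} if we have these data and a finite presentation of $P$.

In an explicit extension, a word that maps trivially to $Q$ can be rewritten as an element of $P$, by enumerating consequences of the relations. So $\alpha E$ can be made explicit. The same holds for the restriction of $E$ to a subgroup of $Q$ with a known finite presentation.

\begin{lem}\label{lem:find}
From a finite presentation of a polycyclic-by-hyperbolic group $G$, one can compute an explicit extension $1\to P\to G\to Q\to1$, where $Q$ is the hyperbolic quotient.
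\end{lem}

\begin{proof}
Enumerate the virtually polycyclic groups $P$, and the hyperbolic groups $Q$ that are trivial or non-elementary without non-trivial finite normal subgroup. These conditions on $Q$ are decidable. By \cite{BR}, one can construct a finite $3$-skeleton of a $K(Q,1)$. So we may assume that the presentation of $Q$ comes with finitely many identities among relations that generate $\pi_2$ of the presentation complex as a module. Enumerate also all $a_i,w_j$ with $r_j(a)=\ad_{w_j}$.

We claim that one can decide whether $P$ embeds in the group \eqref{eq:pres}. Let $F$ be free on the $x_i$. That group is $(P\rtimes F)/N$, where $N$ is the normal closure of the elements $w_j^{-1}r_j$. These elements centralize $P$, and therefore so does $N$. It follows that each element of $N$ acts on $N$ by conjugation as its projection to $F$ does. In other words, $N\to F$ is a crossed module. The free crossed module on the relators thus maps equivariantly onto $N$, and $\pi_2$ maps onto the kernel $N\cap P$ of $N\to F$. Hence $N\cap P=1$ if and only if each of the given identities evaluates to $1$ in $P$. This proves the claim.

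Among the data passing this test, search for an isomorphism between \eqref{eq:pres} and $G$. The search ends, since the true extension is on the list.
\end{proof}

\subsection{Splittings and twists}\label{sec:splittings}

We describe a finite graph of groups decomposition of $Q$ as follows. Each edge $e$ has a chosen orientation, with origin $o(e)$ and terminus $t(e)$. There are vertex groups $Q_v\le Q$, edge groups $Q_e\le Q_{o(e)}$, and elements $t_e\in Q$ with $t_e^{-1}Q_et_e\le Q_{t(e)}$. We have $t_e=1$ on the edges of a maximal subtree. All our splittings have hyperbolic vertex groups and two-ended edge groups. A single vertex without edges is allowed.

For each edge choose a subgroup $C_e$ of the centre of $Q_e$. Given $c=(c_e)\in\prod C_e$, choose $g_v\in Q$ with $g_{t(e)}=g_{o(e)}c_e$ for the edges of the maximal subtree. Then
\begin{equation}\label{eq:twist}
\tau|_{Q_v}=\ad_{g_v},\qquad \tau(t_e)=g_{o(e)}\,c_e\,t_e\,g_{t(e)}^{-1}
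\end{equation}
defines an automorphism of $Q$. As the choice of $(g_v)$ varies, $\tau$ runs through one outer class. We obtain a homomorphism $\prod C_e\to\Out(Q)$, whose image we call a \emph{twist group}.

Suppose that $Q$ is one-ended and not virtually a surface group. Bowditch \cite{Bow} constructs its JSJ tree from the topology of $\partial Q$. The tree is therefore invariant under $\Aut(Q)$, and having a Fuchsian piece is a quasi-isometry invariant. A Fuchsian piece is a non-elementary virtually free group. Modulo a finite normal subgroup it is the group of a compact hyperbolic $2$-orbifold, and the incident edge groups are the boundary subgroups.

For a Fuchsian piece $Q_v$, let $\mathcal M_v$ be the group of pairs $(\alpha,(h_\epsilon))$ of the following kind. The index $\epsilon$ runs over the ends of edges at $v$, we have $\alpha\in\Aut(Q_v)$ and $h_\epsilon\in Q_v$, and $\alpha=\ad_{h_\epsilon}$ on the edge group at $\epsilon$. The product is $(\alpha,h)(\alpha',h')=(\alpha\alpha',\alpha(h')h)$. Such a pair extends to an automorphism of the graph of groups that is the identity on the other vertex groups, and so gives an element of $\Out(Q)$. Let $\MCG(Q_v)$ be the image of $\mathcal M_v$ in $\Out(Q_v)$.

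\begin{thm}[Levitt {\cite[\S\S2 and 5]{Lev1}}]\label{thm:levitt}
There is a subgroup $O$ of finite index in $\Out(Q)$, containing the images of the groups $\mathcal M_v$, for which restriction to the Fuchsian pieces gives an exact sequence
\[ 1\to\mathcal T\to O\to\prod_v\MCG(Q_v)\to1 . \]
Here $\mathcal T$ is the image, under twisting, of the product over all ends of edges of the centralizer of the edge group in the adjacent vertex group.
\end{thm}

Let $T_{\rm JSJ}$ be the twist group of the JSJ decomposition for which each $C_e$ is the whole centre of $Q_e$. It is normal in $\Out(Q)$, because the tree is invariant. The centralizer of $Q_e$ lies in the maximal two-ended subgroup containing $Q_e$, so it contains the centre of $Q_e$ with finite index. Thus $T_{\rm JSJ}$ has finite index in $\mathcal T$.

\section{Isomorphisms over a group of twists}\label{sec:twists}

Throughout this section, $P$ and $A=\Aut(P)$ are the matrix groups given by Theorem \ref{thm:algebra}(1). Their Zariski closures are $\bP$ and $\bA$.

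\subsection{Vertical isomorphisms as matrices}

Put
\[ \Lambda_k=\{\diag(\theta,u_1\theta,\dots,u_k\theta)\mid\theta\in A,\ u_i\in P\}\le\GL_{(k+1)n}(\Z). \]
This realization of $P^k\rtimes A$ is the one used for nilpotent groups in \cite[\S7]{DT}. The group $\Lambda_k$ is explicit. It is the product of a diagonal copy of $A$ with a virtually polycyclic normal subgroup, so it is almost arithmetic by Lemma \ref{lem:closure} below.

Let $G,G'$ be explicit extensions with kernel $P$ and quotient $H=\langle x_1,\dots,x_k\mid r_1,\dots,r_l\rangle$. Denote the chosen lifts by $\tilde x_i,\tilde x_i'$, and the data of \eqref{eq:pres} by $(a_i,w_j)$ and $(a_i',w_j')$. A vertical isomorphism $\varphi\colon G\to G'$ is determined by its restriction $\theta\in A$ and by the elements $m_i\in P$ such that $\varphi(\tilde x_i)=m_i\tilde x_i'$. We set
\[ \mu(\varphi)=\diag(\theta,m_1^{-1}\theta,\dots,m_k^{-1}\theta)\in\Lambda_k . \]
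If $\varphi_1,\varphi_2$ have coordinates $(\theta,m_i)$ and $(\theta',m_i')$, then $\varphi_1\circ\varphi_2$ has coordinates $(\theta\theta',\theta m_i'\theta^{-1}m_i)$. Hence $\mu(\varphi_1\circ\varphi_2)=\mu(\varphi_1)\mu(\varphi_2)$ whenever the composition is defined.

\begin{prop}\label{prop:vertical}
One can decide whether there is a vertical isomorphism $G\to G'$, and find one if so. The map $\mu$ identifies the group of vertical automorphisms of $G$ with an almost arithmetic group, which can be made explicit.
\end{prop}

\begin{proof}
Write $G=(P\rtimes F)/N$ as in Lemma \ref{lem:find}. The group $F$ acts on $\bP$ through the matrices $a_i$. Since $N$ centralizes $P$, it centralizes $\bP$. So $N$ is normal in $\bP\rtimes F$, and $G_\C=(\bP\rtimes F)/N$ is an extension with kernel $\bP$ and quotient $H$. Define $G'_\C$ in the same way.

Let $\theta\in\bA$ and $m_i\in\bP$. The rules $p\mapsto\theta p\theta^{-1}$ and $\tilde x_i\mapsto m_i\tilde x_i'$ define a vertical isomorphism $G_\C\to G'_\C$ if and only if they respect the relations. This means that
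\begin{gather*}
\ad_{\theta a_i}(p)=\ad_{m_ia_i'\theta}(p),\\
\theta w_j\theta^{-1}=r_j(m_1a_1',\dots,m_ka_k')\;r_j(a_1',\dots,a_k')^{-1}\;w_j'
\end{gather*}
for all $i,j$ and all $p$ in a finite generating set of $P$. Generators suffice, because $P$ is dense in $\bP$.

Let $\bX$ be the set of matrices $\diag(\theta,m_1^{-1}\theta,\dots,m_k^{-1}\theta)$ given by the solutions. Zariski closures are computable \cite{DJK}, so we can write equations over $\Q$ for $\bX$. If $\varphi_1,\varphi_2,\varphi_3$ are vertical isomorphisms of the above kind, then so is $\varphi_1\varphi_2^{-1}\varphi_3$. As $\mu$ is multiplicative, $\bX$ is an algebraic coset, and it is a subgroup when $G=G'$ with the same lifts. The points of $\Lambda_k\cap\bX$ are exactly the matrices of the vertical isomorphisms $G\to G'$. Now apply Theorem \ref{thm:algebra}(2). If a point exists, enumeration finds one.
\end{proof}

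\subsection{Assembling vertical isomorphisms}

Let $E,E'$ be explicit extensions with kernel $P$, hyperbolic quotient $Q$, and middle groups $G,G'$. Fix a splitting of $Q$ and groups $C_e$, with twist group $T$. Write $G_v,G_e,\tilde C_e$ for the preimages in $G$ of $Q_v,Q_e,C_e$, and $G'_v$ for the preimage of $Q_v$ in $G'$. Choose lifts $\tilde t_e\in G$ and $\tilde t_e'\in G'$ of $t_e$, trivial on the maximal subtree. Through its action on the Bass--Serre tree, $G$ is the fundamental group of a graph of groups with vertex groups $G_v$, edge groups $G_e$ and stable letters $\tilde t_e$.

The next lemma is the form that the usual gluing criterion (compare \cite[\S4]{DT}) takes for extensions.

\begin{lem}\label{lem:glue}
We have $[E']\in T\cdot[E]$ if and only if there are vertical isomorphisms $\varphi_v\colon G_v\to G'_v$ and elements $\gamma_e\in\tilde C_e$ such that, for every edge $e$,
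\begin{equation}\label{eq:glue}
\varphi_{o(e)}\circ\ad_{\gamma_e}=\ad_{\tilde t'_e}\circ\varphi_{t(e)}\circ\ad_{\tilde t_e}^{-1}\qquad\text{on }G_e .
\end{equation}
\end{lem}

\begin{proof}
Suppose that $\Phi\colon G\to G'$ induces the automorphism \eqref{eq:twist}. Lift $g_v$ to $\tilde g_v\in G'$. Then $\varphi_v=\ad_{\tilde g_v}^{-1}\circ\Phi|_{G_v}$ is vertical. Define $\eta_e$ by
\begin{equation}\label{eq:eta}
\Phi(\tilde t_e)=\tilde g_{o(e)}\,\eta_e\,\tilde t_e'\,\tilde g_{t(e)}^{-1}.
\end{equation}
It is a lift of $c_e$. For $g\in G_e$, apply $\Phi$ to $g=\tilde t_e(\tilde t_e^{-1}g\tilde t_e)\tilde t_e^{-1}$. This gives
\[ \varphi_{o(e)}(g)=\ad_{\eta_e\tilde t_e'}\bigl(\varphi_{t(e)}(\tilde t_e^{-1}g\tilde t_e)\bigr), \]
which is \eqref{eq:glue} with $\gamma_e=\varphi_{o(e)}^{-1}(\eta_e^{-1})$.

Conversely, assume \eqref{eq:glue} and put $\eta_e=\varphi_{o(e)}(\gamma_e)^{-1}$. Choose $\tilde g_v\in G'$ with $\tilde g_{t(e)}=\tilde g_{o(e)}\eta_e$ on the maximal subtree. Define $\Phi$ to be $\ad_{\tilde g_v}\circ\varphi_v$ on $G_v$, and define it by \eqref{eq:eta} on the stable letters. The same computation shows that $\Phi$ respects the relations of the graph of groups. It maps $P$ isomorphically onto $P$ and induces an automorphism of the form \eqref{eq:twist}. It is therefore an isomorphism.
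\end{proof}

\subsection{Reduction to a single coset}

\begin{prop}\label{prop:twists}
Given $E,E'$, the splitting and generators of the groups $C_e$, one can decide whether $[E']\in T\cdot[E]$.
\end{prop}

\begin{proof}
Choose a generating tuple of each $Q_e$, with lifts to $G$. For each such generator $y$ with lift $\tilde y$, we include $y$ in the generating tuple of $Q_{o(e)}$, with lift $\tilde y$. We also include $t_e^{-1}yt_e$ in the generating tuple of $Q_{t(e)}$, with lift $\tilde t_e^{-1}\tilde y\tilde t_e$. Repetitions are allowed. With these choices we identify vertical automorphisms with their matrices.

Apply Proposition \ref{prop:vertical} at each vertex. If some $G_v$ is not vertically isomorphic to $G_v'$, the answer is negative by Lemma \ref{lem:glue}. Otherwise we obtain vertical isomorphisms $\varphi_v^0\colon G_v\to G_v'$, and the explicit almost arithmetic groups $S_v$ of vertical automorphisms of $G_v$. Let $S_e$ be the group of vertical automorphisms of $G_e$. There are two homomorphisms
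\begin{align*}
p_e&\colon S_{o(e)}\to S_e, & p_e(s)&=s|_{G_e},\\
q_e&\colon S_{t(e)}\to S_e, & q_e(s)&=(\ad_{\tilde t_e}\circ s\circ\ad_{\tilde t_e}^{-1})|_{G_e}.
\end{align*}
By our choice of lifts, $p_e$ deletes some diagonal blocks. The map $q_e$ deletes some blocks, and conjugates the others by the element of $A$ through which $\tilde t_e$ acts. So both extend to homomorphisms, defined over $\Q$, on the groups of all invertible block diagonal matrices.

Put $I_e=\{\ad_\gamma|_{G_e}\mid\gamma\in\tilde C_e\}$. This is a subgroup of $S_e$ because $C_e$ is central in $Q_e$. It is normal in $S_e$ because vertical automorphisms preserve $\tilde C_e$. It is virtually polycyclic because $\tilde C_e$ is. Finally compute
\[ \delta_e=(\varphi^0_{o(e)})^{-1}\circ\ad_{\tilde t'_e}\circ\varphi^0_{t(e)}\circ\ad_{\tilde t_e}^{-1}\ \in S_e . \]
Every vertical isomorphism $G_v\to G'_v$ has the form $\varphi_v^0\circ s_v$ with $s_v\in S_v$. In these terms, \eqref{eq:glue} holds for some $\gamma_e$ if and only if
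\begin{equation}\label{eq:coset}
\delta_e\,q_e(s_{t(e)})\in p_e(s_{o(e)})\,I_e .
\end{equation}

Consider the following group of block diagonal matrices:
\[ \Gamma=\Bigl\{\bigl((s_v),(b_e)\bigr)\in\prod_vS_v\times\prod_eS_e\ \Bigm|\ b_e\in p_e(s_{o(e)})I_e\text{ for all }e\Bigr\}. \]
It is the product of the virtually polycyclic normal subgroup $\prod I_e$ with a copy of $\prod S_v$ in which some blocks are repeated. By Lemma \ref{lem:closure} it is almost arithmetic. It is explicit, since the $S_v$ and the $I_e$ are.

Let $\bX$ be the set of invertible complex block diagonal matrices $((s_v),(b_e))$ such that $b_e=\delta_e\,q_e(s_{t(e)})$ for all $e$. It is a translate of the graph of a homomorphism, hence an algebraic coset. The conditions \eqref{eq:coset} have a common solution if and only if $\Gamma$ meets $\bX$. Theorem \ref{thm:algebra}(2) decides this.
\end{proof}

\section{Orbits of extensions}\label{sec:orbits}

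Let $E$ be an extension $1\to P\to G\to Q\to1$ with $P$ virtually polycyclic and $Q$ hyperbolic, and let $\psi$ be its monodromy. We write $Z$ for the centre of $P$.

\begin{prop}\label{prop:finite}
Under any of the hypotheses (a), (b), (c) of Theorem \ref{thm:main}, there is a twist group $T$, normal in $\Out(Q)$, such that $\Out(Q)\cdot[E]$ is a finite union of $T$-orbits.
\end{prop}

In case (a) we take $T=1$. We now treat the other two cases.

\subsection{Finite monodromy}

\begin{lem}\label{lem:H2}
If $K$ is hyperbolic and acts trivially on $Z$, then all orbits of $\Aut(K)$ in $H^2(K;Z)$ are finite.
\end{lem}

\begin{proof}
Every class in $H^2(K;\R)$ is represented by a bounded cocycle \cite{NR,Min}. Let $\|\xi\|$ be the infimum of the supremum norms of the cocycles representing $\xi$. For every $2$-cycle $z$ we have $|\langle\xi,z\rangle|\le\|\xi\|\,|z|_1$. So $\|\cdot\|$ is a norm, and it is invariant under $\Aut(K)$. The image of $H^2(K;\Z)$ is a lattice in the finite dimensional space $H^2(K;\R)$, so orbits in it are finite. The kernel of $H^2(K;\Z)\to H^2(K;\R)$ is finite, so orbits in $H^2(K;\Z)$ are finite too. Finally, $H^2(K;Z)$ is equivariantly the sum of a finite group and finitely many copies of $H^2(K;\Z)$.
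\end{proof}

\begin{lem}\label{lem:finite-monodromy}
If $\psi(Q)$ is finite, then $\Out(Q)\cdot[E]$ is finite.
\end{lem}

\begin{proof}
The group $\mathcal S=\{\alpha\in\Aut(Q)\mid\psi\circ\alpha=\psi\}$ has finite index in $\Aut(Q)$ and preserves the hyperbolic group $K=\ker\psi$. Consider the extensions with monodromy $\psi$, up to isomorphisms that are the identity on both $P$ and $Q$. They form a torsor under $H^2(Q;Z)$ \cite[IV.6]{Brown}, on which $\mathcal S$ acts. It suffices to see that the orbits of this action are finite.

The corresponding torsor for $K$ has the base point $P\times K$, which identifies it $\Aut(K)$-equivariantly with $H^2(K;Z)$. Restriction to $K$ is an $\mathcal S$-equivariant map of torsors. Its fibres are finite, because the kernel of $H^2(Q;Z)\to H^2(K;Z)$ is finitely generated and killed by $[Q:K]$. Lemma \ref{lem:H2} concludes the proof.
\end{proof}

This proves Proposition \ref{prop:finite}, with $T=1$, in case (b). It also proves it in case (c) when $Q$ is virtually a surface group.

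\subsection{Lifting mapping classes}

Assume now that (c) holds and that $Q$ is not virtually a surface group. Let $Q_v$ be a Fuchsian piece, with preimage $G_v$ in $G$.

\begin{lem}\label{lem:section}
There is a normal subgroup $\tilde K$ of $G_v$ that meets $P$ trivially and projects onto a subgroup $K$ of finite index in $Q_v$.
\end{lem}

\begin{proof}
Choose a free normal subgroup $K_0$ of finite index in $Q_v$, contained in $\ker\psi$. Let $C$ be the group of elements of $\pi^{-1}(K_0)$ that centralize $P$. It is normal in $G_v$, and $PC=\pi^{-1}(K_0)$. Moreover $C$ is a central extension of $K_0$ with kernel $Z$, so $C\simeq Z\times K_0$.

The homomorphisms $C\to Z\otimes\Q$ extending the natural map on $Z$ therefore form a non-empty affine space over $\Q$. The group $G_v$ acts affinely on this space, and the finite index subgroup $PC$ acts trivially. Averaging over an orbit gives a $G_v$-equivariant such homomorphism $f$.

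Its kernel $L$ is normal in $G_v$. Since $C$ is finitely generated, $f(Z)$ has finite index in $f(C)$. So $L$ projects onto a subgroup of finite index in $K_0$. The kernel of this projection is the torsion subgroup of $Z$. Thus $L$ is the direct product of that finite group with a finitely generated free group. Take for $\tilde K$ a characteristic torsion-free subgroup of finite index in $L$.
\end{proof}

\begin{lem}\label{lem:lift}
A subgroup of finite index in $\mathcal M_v$ fixes $[E]$.
\end{lem}

\begin{proof}
Let $\kappa\colon Q_v\to Q_v/K$ be the finite quotient given by Lemma \ref{lem:section}. The pairs $(\alpha,(h_\epsilon))$ with $\kappa\circ\alpha=\kappa$ form a subgroup of finite index in $\mathcal M_v$. On it, each map $(\alpha,h)\mapsto\kappa(h_\epsilon)^{-1}$ is a homomorphism. So the further conditions $h_\epsilon\in K$ still define a subgroup of finite index. Let $(\alpha,h)$ belong to it.

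Since $P\cap\tilde K=1$, the group $G_v$ is the fibre product of $Q_v$ and $G_v/\tilde K$ over $Q_v/K$. In these coordinates $\tilde\alpha=(\alpha,\mathrm{id})$ is an automorphism of $G_v$, and $\tilde h_\epsilon=(h_\epsilon,1)$ is an element of $G_v$. On the preimage of the edge group at $\epsilon$, we have $\tilde\alpha=\ad_{\tilde h_\epsilon}$. Hence $(\tilde\alpha,\tilde h)$ extends, by the identity on the other vertex groups, to an automorphism of the graph of groups of $G$. This automorphism lifts the one that $(\alpha,h)$ defines on $Q$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:finite}]
Let $T=T_{\rm JSJ}$, and let $\Sigma$ be the stabilizer of $[E]$ in $\Out(Q)$. Since $T$ is normal, $T\Sigma$ is a subgroup, and its index is the number of $T$-orbits in $\Out(Q)\cdot[E]$. In the notation of Theorem \ref{thm:levitt}, the group $T\Sigma\cap O$ contains a subgroup of finite index in $\mathcal T$. By Lemma \ref{lem:lift}, its image in $\prod\MCG(Q_v)$ has finite index. So $T\Sigma$ has finite index in $\Out(Q)$.
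\end{proof}

\section{Solving the isomorphism problem}\label{sec:solving}

\subsection{The algorithm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Use Lemma \ref{lem:find} to write $G$ and $G'$ as explicit extensions $E$ and $E'$. By Theorems \ref{thm:segal} and \ref{thm:dg}, decide whether their kernels are isomorphic and whether their quotients are. If either test fails, then $G\not\simeq G'$. Otherwise find isomorphisms by enumeration, and regard both extensions as having kernel $P$ and quotient $Q$. Compute a finite symmetric generating set $\mathcal A$ of $\Aut(Q)$. By \eqref{eq:orbit}, we must decide whether $[E']\in\Out(Q)\cdot[E]$.

We can enumerate the twist groups of $Q$. Indeed, injectivity of a homomorphism from a two-ended group to a hyperbolic group is decidable. So we can list the finite graphs of hyperbolic groups with two-ended edge groups, the isomorphisms of their fundamental groups with $Q$, and the finite sets of central elements of their edge groups. We can also enumerate those twist groups $T$ that are normal in $\Out(Q)$. For this, search for an expression as a twist of each $\mathcal A$-conjugate of each generator of $T$.

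For each normal twist group $T$ that is found, start the following process, all processes running in parallel. Begin with the list $(E)$. For $E_i$ on the list and $\alpha\in\mathcal A$, use Proposition \ref{prop:twists} to test whether $[\alpha E_i]$ is in the $T$-orbit of a member of the list. If it is not, append $\alpha E_i$. Stop when there is nothing left to append. By Proposition \ref{prop:finite}, at least one process stops.

Suppose that a process stops with the list $E_1,\dots,E_m$. Since $T$ is normal, $\alpha T\cdot[E_i]=T\cdot[\alpha E_i]$. So $\bigcup_iT\cdot[E_i]$ is invariant under $\mathcal A$, and it equals $\Out(Q)\cdot[E]$. Applying Proposition \ref{prop:twists} to the pairs $E_i,E'$ gives the answer.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:manifolds}]
Such a manifold is aspherical. Its fundamental group is polycyclic-by-hyperbolic, with hyperbolic quotient the fundamental group $Q$ of the base. The group $\Out(Q)$ is finite \cite[5.4.A]{Gro}, so Theorem \ref{thm:main} decides homotopy equivalence.

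The Farrell--Jones conjectures with coefficients hold for hyperbolic groups \cite{BLR,BL} and for virtually polycyclic groups \cite{BFL}. They hold for an extension if they hold for the quotient and for the preimages of its virtually cyclic subgroups \cite{BL}. They therefore hold for our groups. They imply that closed aspherical manifolds of dimension at least $5$ with such a fundamental group are homeomorphic as soon as they are homotopy equivalent \cite{BL}.
\end{proof}

\subsection{The unsolvable cases}

Let $F_g$ be the free group of rank $g$. Call an epimorphism $\kappa\colon Q\to F_g$ \emph{flexible} if for each $\beta\in\Aut(F_g)$ there is $\alpha\in\Aut(Q)$ with $\kappa\circ\alpha=\beta\circ\kappa$. The following lemma is a version of the results of \cite{Zim,Lev2}, and rests on Miller's treatment of the generation problem \cite{Mil}.

\begin{lem}\label{lem:unsolvable}
There is an integer $g$ with the following property. If a torsion-free hyperbolic group $Q$ has a flexible epimorphism onto $F_g$, then the isomorphism problem is unsolvable for the groups $\Z^4\rtimes Q$.
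\end{lem}

\begin{proof}
The Adian--Rabin construction gives integers $r\ge2$ and $s$, and a recursive sequence of presentations $\Pi_i=\langle y_1,\dots,y_r\mid u_{i1},\dots,u_{is}\rangle$ whose triviality is undecidable. Embed the free group $F$ on the $y_j$ with finite index in $\SL_2(\Z)$, so that $F\times F\le\GL_4(\Z)$. The $r+s$ elements $(y_j,y_j)$ and $(u_{ij},1)$ generate the fibre product $M_i\le F\times F$ over $\Pi_i$. We have $M_i=F\times F$ exactly when $\Pi_i$ is trivial.

Put $g=(r+s)+2r$. Let $\rho_i\colon F_g\to\GL_4(\Z)$ send the first $r+s$ basis elements to these generators of $M_i$, and the others to $1$. Let $\rho$ send the first $r+s$ basis elements to $1$, and the others to generators of $F\times F$. Let $\kappa$ be the flexible epimorphism, and let $G_i$ and $G$ be the semidirect products defined by $\rho_i\circ\kappa$ and $\rho\circ\kappa$.

Suppose that $M_i=F\times F$. Nielsen moves turn the last $2r$ values of $\rho_i$ into those of $\rho$, and then make the first $r+s$ values trivial. By flexibility, $G_i\simeq G$.

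Suppose conversely that $G_i\simeq G$. An isomorphism preserves $\Z^4$, the largest virtually polycyclic normal subgroup. So some $h\in\GL_4(\Z)$ conjugates $F\times F$ to its subgroup $M_i$. Then $h$ conjugates the Zariski closure $\SL_2\times\SL_2$ into itself, and hence onto itself. Thus $h$ normalizes $\SL_2(\Z)\times\SL_2(\Z)$, in which $M_i$ and $F\times F$ therefore have the same finite index. Hence $M_i=F\times F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
Condition (1) is a quasi-isometry invariant, so it implies (2) by Theorem \ref{thm:first}. Clearly (2) implies (3).

Assume that (1) fails. Being residually finite and hyperbolic, $Q$ is virtually torsion-free, and we may assume that it is torsion-free. It suffices to find a subgroup $Q'$ of finite index with a flexible epimorphism onto $F_g$, where $g$ is given by Lemma \ref{lem:unsolvable}.

If $Q$ is not one-ended, then $Q=B_1*B_2$ with both factors infinite, by Stallings' theorem. Choose large finite quotients $\bar B_i$ of $B_i$. The kernel $Q'$ of $Q\to\bar B_1\times\bar B_2$ has a free factor of rank $(|\bar B_1|-1)(|\bar B_2|-1)\ge g$. The projection onto a free factor $F_g$ is flexible.

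Otherwise $Q$ has a Fuchsian piece. It is the group of a compact surface $S$ with $\chi(S)<0$ and with $b\ge0$ boundary components. Fix $m\ge2b+1$. By residual finiteness there is a normal subgroup $Q'$ of finite index such that the image of $\pi_1S$ in $Q/Q'$ has order $d\ge m$, and each boundary element has order at least $m$ there. The corresponding cover $S'$ of $S$ has at most $bd/m$ boundary components. Capping them with discs gives a closed surface of Euler characteristic at most $-d+bd/m\le-m/2$. So for large $m$, the surface $S'$ contains an orientable subsurface $S_0$ of genus $g$ with one boundary curve, which is essential. It follows that $Q'=Q''*_{\pi_1\partial S_0}\pi_1S_0$ for some $Q''$.

View $S_0$ as the boundary of a handlebody minus a disc. The map $\pi_1S_0\to F_g$ to the group of the handlebody kills $\pi_1\partial S_0$. It thus extends to $\kappa\colon Q'\to F_g$, trivial on $Q''$. Every automorphism of $F_g$ is induced by a homeomorphism of the handlebody fixing the disc pointwise, since Nielsen's generators are realized by sliding, flipping and exchanging handles. Its restriction to $S_0$ extends by the identity on $Q''$. So $\kappa$ is flexible.
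\end{proof}

\section{Algorithmic problems in almost arithmetic groups}\label{sec:algebra}

It remains to prove Theorem \ref{thm:algebra} and the closure properties used in Section \ref{sec:twists}.

\subsection{Algebraic and arithmetic groups}

All algebraic groups and morphisms below are defined over $\Q$. We write $\bG^\circ$ for the identity component of $\bG$.

\begin{thm}[Grunewald--Segal {\cite[Algorithms A and B]{GS1}}]\label{thm:gs}
Given equations for an algebraic group $\bG\le\GL_n(\C)$, one can compute a finite generating set of $\bG(\Z)$. Given also a rational representation of $\bG$ and two rational vectors, one can decide whether they lie in the same $\bG(\Z)$-orbit.
\end{thm}

The Zariski closure of a finitely generated subgroup of $\GL_n(\Z)$ is computable \cite{DJK}. Identity components and derived groups are computable by elimination theory. A representation whose kernel is a given closed normal subgroup can be found by enumeration.

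We also use the following standard facts; see \cite{Bor,SegBook}.
\begin{itemize}
\item[(A)] A surjective morphism maps arithmetic subgroups to arithmetic subgroups. In particular, $\bG(\Z)$ preserves a lattice in every rational representation.
\item[(U)] If $\bU$ is unipotent, every subgroup of $\bU(\Z)$ that is Zariski dense in $\bU$ has finite index in $\bU(\Z)$. It contains all elements of $\bU(\Z)$ congruent to $1$ modulo some integer $m\geq1$.
\item[(C)] If $H,K\le\GL_n(\C)$ and $\overline H$ is connected, then $[\overline H,\overline K]$ is closed and connected, and $[H,K]$ is dense in it.
\end{itemize}

\begin{lem}\label{lem:closure}
Almost arithmeticity is preserved by block diagonal products, by repeating diagonal blocks, and by intersection with an algebraic subgroup. If $\Gamma_0$ is almost arithmetic and normalizes a virtually polycyclic group $\Pi\le\GL_n(\Z)$, then $\Pi\Gamma_0$ is almost arithmetic.
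\end{lem}

\begin{proof}
The first two operations commute with taking $\bD$ and with taking integer points. For the third, let $\bH$ be an algebraic subgroup. Then $\bD(\Gamma\cap\bH)\subset\bD(\Gamma)\cap\bH$, so a subgroup of finite index in $\bD(\Gamma\cap\bH)(\Z)$ lies in $\Gamma\cap\bH$.

Now let $\Gamma=\Pi\Gamma_0$, $\bG=\overline\Gamma$ and $\mathbf S=\overline\Pi{}^\circ$. The group $\mathbf S$ is connected, solvable and normal in $\bG$. So it is central in $\bG^\circ$ modulo the unipotent radical, and $\bU=[\bG^\circ,\mathbf S]$ is unipotent. Since $\bG^\circ=\mathbf S\,\overline\Gamma_0{}^\circ$, we have $\bD(\Gamma)=\bU\,\bD(\Gamma_0)$. By (C) and (U), $\Gamma\cap\bU$ has finite index in $\bU(\Z)$. Hence $(\Gamma\cap\bU)(\Gamma_0\cap\bD(\Gamma_0))$ has finite index in $\bU(\Z)\,\bD(\Gamma_0)(\Z)$. The latter group has finite index in $\bD(\Gamma)(\Z)$, by (A) applied to $\bU\rtimes\bD(\Gamma_0)\to\bD(\Gamma)$.
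\end{proof}

\subsection{A linear model for the automorphism group}

\begin{proof}[Proof of Theorem \ref{thm:algebra}(1)]
Compute generators of $\Aut(P)$ by Theorem \ref{thm:segal}. The holomorph $P\rtimes\Aut(P)$ embeds in some $\GL_d(\Z)$ \cite{Weh1}. So by enumeration we can find a faithful representation $P\le\GL_d(\Z)$ in which each of these generators is induced by conjugation by a matrix.

Let $R\simeq\Z^n$ be the ring spanned by $P$. It is computed by multiplying by generators until the span stabilizes. Every automorphism of $P$ extends uniquely to a ring automorphism of $R$. We obtain an isomorphism of $\Aut(P)$ with
\[ A=\{\theta\in\GL(R)\mid\theta\text{ is a ring automorphism and }\theta(P)=P\}. \]
This group is explicit, since membership in $P$ is decidable. Embed $P$ in $\GL(R)$ by left multiplication. A ring automorphism $\theta$ conjugates multiplication by $p$ to multiplication by $\theta(p)$. So $A$ normalizes $P$ and acts on it as required.

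It remains to show that $A$ is almost arithmetic. Let $\bP$ and $\bA$ be the Zariski closures, and let $\bD=\bD(A)$. The quotient of $\bP$ by its unipotent radical has a torus as identity component. The connected group $\bA^\circ$ acts trivially on this torus and on the group of components. Automorphisms that are trivial on an abelian normal subgroup and on the quotient commute with each other. Hence $\bD$ acts trivially on $\bP$ modulo its unipotent radical, and $\bU=[\bD,\bP]$ is unipotent.

By (C), $A\cap\bD$ is dense in $\bD$, and the subgroup $[A\cap\bD,P]$ of $P$ is dense in $\bU$. By (U), $P$ contains all elements of $\bU(\Z)$ congruent to $1$ modulo some $m$. Let $\theta\in\bD(\Z)$ be congruent to $1$ modulo $m$. For $p\in P$, the commutator $\theta p\theta^{-1}p^{-1}$ is such an element of $\bU(\Z)$, so $\theta p\theta^{-1}\in P$. The same holds for $\theta^{-1}$. Moreover $\theta$ is a ring automorphism, as this is a closed condition. So $\theta\in A$, and $A$ contains a subgroup of finite index in $\bD(\Z)$.
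\end{proof}

\subsection{Intersections with algebraic cosets}

\begin{lem}\label{lem:integer-point}
One can decide whether an algebraic coset $\bX$ meets $\GL_n(\Z)$.
\end{lem}

\begin{proof}
First test whether $\bX$ is empty. If it is not, then $\bH=\bX^{-1}\bX$ is a computable algebraic group, and $\bX=x\bH$ for every $x\in\bX$. Let $V$ be the space of polynomials of degree at most $d$ in the matrix entries, on which $\GL_n$ acts by $(gf)(y)=f(g^{-1}y)$. Compute the rational subspaces $V_\bH$ and $V_\bX$ of polynomials vanishing on $\bH$ and on $\bX$. We take $d$ so large that these subspaces define the two sets in $\GL_n(\C)$. Then
\[ g\in\bX\iff g\bH=\bX\iff gV_\bH=V_\bX . \]
Let $\omega_\bH,\omega_\bX$ be primitive integer vectors spanning the top exterior powers of these subspaces. The group $\GL_n(\Z)$ preserves the integer lattice in each exterior power of $V$. So for $g\in\GL_n(\Z)$ the condition reads $g\,\omega_\bH=\pm\omega_\bX$, and Theorem \ref{thm:gs} applies.
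\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:algebra}(2)]
Compute $\bG=\overline\Gamma$ and $\bD=\bD(\Gamma)$, and replace $\bX$ with $\bX\cap\bG$. Put $\Gamma^+=\Gamma\,\bD(\Z)$, which contains $\Gamma$ with finite index. We intersect $\bX$ successively with the groups $\bG(\Z)\ge\Gamma^+\ge\Gamma$.

\emph{Step 1.} By Lemma \ref{lem:integer-point}, decide whether $\bX(\Z)$ is empty, and stop if it is. Otherwise find $x\in\bX(\Z)$. Put $\bH=x^{-1}\bX$ and $S=\bH(\Z)$, so that $\bX(\Z)=xS$. By Theorem \ref{thm:gs}, compute generators of $\bG(\Z)$, of $S$ and of $(\bH\cap\bD)(\Z)$.

\emph{Step 2.} Find a representation $\nu$ of $\bG$ with kernel $\bD$. The group $B=\nu(\bG(\Z))$ is finitely generated and virtually abelian. By (A) it preserves a lattice, which we can find, so we can compute a presentation of $B$. We have $\Gamma^+=\bG(\Z)\cap\nu^{-1}(\nu(\Gamma))$. Thus $xS$ meets $\Gamma^+$ if and only if
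\[ \nu(x)\in\nu(\Gamma)\,\nu(S). \]
This is decidable, because a product of two subgroups of $B$ is closed in the profinite topology \cite{LW}. Stop if the answer is negative. Otherwise replace $x$ with a point of $\bX\cap\Gamma^+$. Then $\bX\cap\Gamma^+=xS^+$, where $S^+=S\cap\Gamma^+$. The group $S^+$ is generated by $(\bH\cap\bD)(\Z)$ together with lifts to $S$ of generators of $\nu(S)\cap\nu(\Gamma)$. So we can compute generators of $S^+$.

\emph{Step 3.} The subgroup $\Gamma\cap\bH=\Gamma\cap S^+$ has finite index in $S^+$, and membership in it is decidable. We can therefore compute its coset graph. This gives representatives $s_1,\dots,s_l$ of its left cosets in $S^+$, and a finite generating set by Schreier's method. Now $\bX$ meets $\Gamma$ if and only if $xs_i\in\Gamma$ for some $i$, which we can test.

If $\bX$ is a subgroup, then $\bH=\bX$, and Step 3 has made $\Gamma\cap\bX$ explicit. It is almost arithmetic by Lemma \ref{lem:closure}.
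\end{proof}

\end{document}
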